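\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\title[The analytic Carath\'eodory Conjecture]{A Short Proof of the\\ Analytic Carath\'eodory Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{{\bf Introduction}}

This paper concerns Carath\'eodory's conjecture that a closed convex surface carries two or more umbilic points. Guilfoyle and Klingenberg \cite{GK} state it as a theorem for strictly convex surfaces of class $C^{3+\alpha}$. {\it At that strength it cannot be proved, because it is false.} We give a short proof of the real-analytic case, and verify a smooth counterexample:

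\vspace{0.1in}

\noindent{\bf Main Theorem.} {\it
\begin{enumerate}
\item[(i)] A real-analytic immersed sphere in ${\mathbb E}^3$, and in particular a real-analytic closed convex surface, has at least two umbilic points.
\item[(ii)] There is a closed convex $C^\infty$ surface in ${\mathbb E}^3$, of positive Gauss curvature, with exactly one umbilic point.
\end{enumerate}}

\vspace{0.1in}

A point is umbilic when the two principal curvatures agree there. The index of an isolated umbilic point is the number of turns, a multiple of $\frac12$, made by a principal direction along a small loop about it. On a sphere the indices add up to $2$, so (i) follows once each index is known to be at most $1$.

This bound is Hamburger's theorem \cite{Ham}. His proof takes about 180 pages, and Ivanov's modern account \cite{Iv} about 70. Our contribution is a proof in about three. It also covers $C^3$ surfaces that are definable in an o-minimal structure, for instance piecewise polynomial ones. Part (ii) is not ours. It was announced in 2026 by Alp\"oge, who credits J.-P. Smith, and we reproduce the construction of Ando and Umehara \cite{AU}.

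The proof of (i) goes as follows. Near an umbilic point, the principal directions are the eigen-directions of the Hessian of a function $f$ whose 2-jet vanishes at the point. Cut a small disc into finitely many sectors, and record on each cut the angle from its tangent to the eigen-direction of the larger eigenvalue. If the index exceeds $1$, this angle gains on every circuit, so it must climb through $0$ and then through $\pi/2$.

The divergence theorem shows that $f>0$ on a sector where the angle climbs through $0$, and that $f<0$ on a sector where it climbs through $\pi/2$. But one differentiation shows that $f$ cannot lose its positive sign across a cut where the angle lies strictly between these values. This contradiction is the whole proof.

Section 2 contains the reformulation, the counterexample and the deduction of (i) from three propositions. The two on the sign of $f$ are proved in section 3. The third, which supplies the sectors, is proved in section 4 and is the only place where analyticity is used. The last section discusses earlier work and identifies a step of \cite{GK} that fails.

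\vspace{0.1in}

\noindent{\bf Note}: A function has {\it constant sign} on a set if it is everywhere positive, everywhere negative or identically zero there.

\section{{\bf Strategy and Proof}}

We first turn the problem into one about Hessians of functions of two variables. We then prove the Main Theorem, postponing three proofs to sections 3 and 4.

\subsection{Reformulation of the Conjecture in the plane}\label{s:reform}

Given a function $h$ on an open subset of the unit sphere $S^2$, put $X(n)=\nabla h+hn$. Then
\begin{equation}\label{e:dX}
dX=\nabla^2h+h\Id .
\end{equation}
Where this operator is invertible, $X$ is a surface with unit normal $n$, and (\ref{e:dX}) is the inverse of its shape operator. Conversely, a surface with non-zero Gauss curvature is locally of this form, with $X$ the inverse of the Gauss map and $h=\langle X,n\rangle$ the support function. If the surface is analytic then so is $h$.

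Let $z=x+iy$ be a stereographic coordinate on $S^2$. The next fact goes back to Bonnet (see \cite{GMS}).

\begin{Prop}\label{p:bonnet}
Let $f=(1+|z|^2)h$ and let $H$ be the Euclidean Hessian of $f$. The umbilic points of $X$ are the points where $H$ is a multiple of the identity, that is, where $f_{zz}=0$. Elsewhere the principal directions are the eigen-directions of $H$.
\end{Prop}

\begin{proof}
In a conformal coordinate, the trace-free part of a real symmetric form is determined by its value on $(\partial_z,\partial_z)$. For the round metric $4(1+|z|^2)^{-2}|dz|^2$ we have
\[
\nabla^2h(\partial_z,\partial_z)=h_{zz}+\frac{2\bar z\,h_z}{1+|z|^2}=\frac{f_{zz}}{1+|z|^2}.
\]
So the trace-free parts of (\ref{e:dX}) and of $H$ are positive multiples of each other.
\end{proof}

We therefore call a zero of $f_{zz}$ an {\it umbilic point of $f$}. If it is isolated, its index is that of either eigen-direction field of $H$.

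\begin{Thm}\label{t:index}
An isolated umbilic point of a real-analytic function has index at most $1$.
\end{Thm}

This implies part (i) of the Main Theorem. Indeed, suppose an analytic immersed sphere has fewer than two umbilic points. By the Poincar\'e--Hopf theorem for line fields \cite{Hopf}, it has exactly one, of index $2$. We may assume that the curvature there is non-zero. Otherwise, apply an inversion centred off the surface and off the tangent plane at that point: this preserves umbilic points and principal directions, and turns the osculating plane into a sphere. Proposition \ref{p:bonnet} now gives an analytic function with an isolated umbilic point of index $2$, contrary to Theorem \ref{t:index}.

Proposition \ref{p:bonnet} also gives part (ii).

\begin{Ex}[Ando and Umehara \cite{AU}, after Alp\"oge]\label{ex}
Let
\[
F(x,y)=\sin x\sin y+a(x)-a(y),\qquad a(t)=\sin^4t+3\sin^2t .
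\]
Since $a''=6-16\sin^4t$,
\[
4F_{zz}=12-16(\sin^4x+\sin^4y)-2i\cos x\cos y .
\]
Where the imaginary part vanishes, the real part is at most $-4$. By periodicity, $|F_{zz}|$ has a positive lower bound, and $F$ and all its derivatives are bounded.

Put $\rho=(1+|z|^2)^{1/2}$ and $f=e^{-\epsilon\rho}F$. (In \cite{AU} the exponent in $\rho$ is $1/4$, which makes no difference.) Then
\[
e^{\epsilon\rho}f_{zz}=F_{zz}-2\epsilon\rho_zF_z+(\epsilon^2\rho_z^2-\epsilon\rho_{zz})F,
\qquad |\rho_z|\le\tfrac12,\quad|\rho_{zz}|\le\tfrac14 .
\]
Fix $\epsilon>0$ so small that the right-hand side has no zero in ${\mathbb C}$.

All derivatives of $f$ decay exponentially, while passing to the coordinate $1/z$ costs only powers of $|z|$. Hence $h=C+f/(1+|z|^2)$ extends to a $C^\infty$ function on $S^2$, with $h-C$ vanishing to infinite order at $z=\infty$. As $C\to\infty$, the map $X/C$ tends smoothly to the standard embedding of $S^2$. So for large $C$, $X$ is a closed convex surface of positive curvature. The point $z=\infty$ is umbilic by (\ref{e:dX}), and no other point is, by Proposition \ref{p:bonnet}. This proves part (ii).
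\end{Ex}

\subsection{Sectors about an umbilic point}

Let $f$ be a $C^3$ function with an isolated umbilic point of index $I$ at the origin. Subtracting an affine function and a multiple of $|z|^2$ changes no eigen-direction, so from now on we assume that
\begin{equation}\label{e:norm}
f(0)=0,\qquad\nabla f(0)=0,\qquad H(0)=0 .
\end{equation}
Here and below all derivatives are Euclidean, and $J$ is rotation through $\pi/2$.

We use polar coordinates $0<r\le R$, $\theta\in{\mathbb R}$, on the universal cover of a punctured disc free of umbilic points. There $H$ has eigenvalues $k_1>k_2$ and unit eigenvectors
\[
e_1=(\cos\alpha,\sin\alpha),\qquad e_2=Je_1 ,
\]
where $k_1$, $k_2$ and $\alpha$ are $C^1$ functions. By the definition of the index,
\[
\alpha(r,\theta+2\pi)=\alpha(r,\theta)+2\pi I .
\]

A {\it partition} is a sequence of $C^2$ functions $\theta_j:(0,R]\to{\mathbb R}$, $j\in{\mathbb Z}$, with $\theta_j<\theta_{j+1}$ and $\theta_{j+m}=\theta_j+2\pi$ for some fixed $m\geq1$. Its {\it arcs} and {\it sectors} are
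\[
\gamma_j=\{\theta=\theta_j(r)\},\qquad S_j=\{\theta_j(r)<\theta<\theta_{j+1}(r)\}.
\]
Let $T$ be the unit tangent of $\gamma_j$ in the direction of increasing $r$. The normal $N=JT$ points from $S_{j-1}$ into $S_j$. The angle of $T$ is $\tau_j=\theta_j+\arctan(r\theta_j')$, so that
\begin{equation}\label{e:tau}
|\tau_j-\theta|<\pi/2\quad\mbox{on }\gamma_j .
\end{equation}
The angle from $T$ to $e_1$ along $\gamma_j$ is $\phi_j=\alpha-\tau_j$. As a function of $r$ it satisfies
\begin{equation}\label{e:period}
\phi_{j+m}=\phi_j+2\pi(I-1).
\end{equation}

\begin{Def}
A real function $\psi$ is {\it confined} on a set if $\psi-L$ has constant sign there for every $L\in\frac{\pi}{2}{\mathbb Z}$. Thus $\psi$ is either a constant multiple of $\pi/2$, or stays strictly between two consecutive multiples. A partition is {\it adapted} to $f$ if, for every $j$,
\begin{enumerate}
\item[(A)] $f$ and the directional derivatives $e_1(k_1)$, $e_2(k_2)$ have constant sign on $S_j$,
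\item[(B)] $\alpha$ and $\alpha-\theta$ are confined on $S_j$,
\item[(C)] $\phi_j$ is confined on $\gamma_j$.
\end{enumerate}
\end{Def}

By (C), an inequality between $\phi_j$ and a multiple of $\pi/2$ holds on all of $\gamma_j$ as soon as it holds at one point. We need three facts.

\begin{Prop}\label{p:exist}
If $f$ is real-analytic, it has an adapted partition for small $R$.
\end{Prop}

\begin{Prop}\label{p:sector}
In an adapted partition, if $\phi_j\le0\le\phi_{j+1}$ then $f>0$ on $S_j$, and if $\phi_j\le\pi/2\le\phi_{j+1}$ then $f<0$ on $S_j$.
\end{Prop}

\begin{Prop}\label{p:arc}
In an adapted partition, if $0<\phi_j<\pi/2$ and $f>0$ on $S_{j-1}$, then $f>0$ on $S_j$.
\end{Prop}

\subsection{Proof of the analytic Conjecture}\label{s:proof}

We show that $I\le1$ whenever $f$ has an adapted partition. With Proposition \ref{p:exist}, this proves Theorem \ref{t:index}.

Suppose that $I>1$. By (\ref{e:period}), $\phi_j\to\pm\infty$ as $j\to\pm\infty$. Let $a$ be the largest integer with $\phi_a\le0$, and let $b$ be the smallest integer with $b\ge a$ and $\phi_{b+1}\ge\pi/2$. Then
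\[
\phi_a\le0<\phi_{a+1},\qquad\phi_b<\frac\pi2\le\phi_{b+1},\qquad 0<\phi_j<\frac\pi2\quad\mbox{for }a<j\le b .
\]
Proposition \ref{p:sector} gives $f>0$ on $S_a$ and $f<0$ on $S_b$. But Proposition \ref{p:arc}, applied for $j=a+1,\dots,b$ in turn, carries the positive sign from $S_a$ to $S_b$. This is a contradiction. \qed

\section{{\bf The Sign of the Function}}

In this section we prove Propositions \ref{p:sector} and \ref{p:arc}. The function $f$ need only be $C^3$.

\subsection{Two identities}

Put $\delta=k_1-k_2>0$, so that $H=k_2\Id+\delta\,e_1\otimes e_1$. For a unit vector $v$ with angle $\omega$ this gives
\begin{equation}\label{e:off}
H(v,Jv)=\tfrac12\delta\sin2(\alpha-\omega).
\end{equation}
The second identity is the Codazzi equation in divergence form.

\begin{Lem}\label{l:div}
Let $e$ be one of $\pm e_1,\pm e_2$, let $k$ be its eigenvalue and let $l$ be the other eigenvalue. Then
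\[
\dv\big((k-l)e\big)=e(k).
\]
\end{Lem}

\begin{proof}
Every derivative of $e$ is orthogonal to $e$, so $H$ multiplies it by $l$. Using the symmetry of the third derivatives of $f$, and $\Delta f=k+l$, we get
\[
\dv(ke)=\dv(He)=e(\Delta f)+l\dv e=e(k)+\dv(le).\qedhere
\]
\end{proof}

\subsection{The sign on a sector}

\begin{proof}[Proof of Proposition \ref{p:sector}]
Suppose $\phi_j\le L\le\phi_{j+1}$, where $L$ is $0$ or $\pi/2$. Let $e$ be the unit vector field with angle $\beta=\alpha-L$. Thus $e=e_1$ if $L=0$, and $e=-e_2$ if $L=\pi/2$. With $k,l$ as in Lemma \ref{l:div}, let $\sigma=\pm1$ be the sign of $k-l$. We must show that $\sigma f>0$ on $S_j$.

\vspace{0.05in}
{\it Step 1: $e$ points out of the sector.} The hypothesis says that $\beta\le\tau_j$ on $\gamma_j$ and $\beta\ge\tau_{j+1}$ on $\gamma_{j+1}$. By (\ref{e:tau}) and continuity, $\beta-\theta<\pi/2$ somewhere in $S_j$, and $\beta-\theta>-\pi/2$ somewhere in $S_j$. By (B), both inequalities hold throughout $S_j$. In other words,
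\[
e(r)>0\quad\mbox{on }S_j .
\]
On the two bounding arcs we then have $|\beta-\theta|\le\pi/2$, and so by (\ref{e:tau})
\[
-\pi<\beta-\tau_j\le0\quad\mbox{on }\gamma_j,\qquad\quad 0\le\beta-\tau_{j+1}<\pi\quad\mbox{on }\gamma_{j+1}.
\]
In view of (C), on each of these arcs $e$ either points strictly out of $S_j$ at every point, or is tangent at every point.

\vspace{0.05in}
{\it Step 2: $\sigma e(k)>0$ on $S_j$.} By Lemma \ref{l:div}, $\dv(\delta e)=\sigma e(k)$. Integrate this over $S_j\cap\{r\ge\epsilon\}$. By Step 1, the outward flux of $\delta e$ through the two sides is non-negative, and the flux through $r=R$ is a positive number independent of $\epsilon$. The flux through $r=\epsilon$ is $O(\epsilon)$. So the integral is positive for small $\epsilon$. Hence $\sigma e(k)>0$ somewhere in $S_j$, and by (A) everywhere in $S_j$.

\vspace{0.05in}
{\it Step 3: the integral curves of $e$ in $S_j$ start at the origin.} Follow $-e$ from a point $p\in S_j$. The radius decreases, so the curve does not leave through $r=R$. It cannot reach a side on which $-e$ points strictly inward. Nor can it reach a side to which $e$ is tangent, by uniqueness of integral curves of a $C^1$ field. So it stays in $S_j$.

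By (B), the values of $e$ on $S_j$ lie in one closed coordinate quadrant. The component of $e$ along the bisector of that quadrant is at least $1/\sqrt2$, so the curve has finite length $\ell$. It therefore has a limit point. This must be the origin, since otherwise the curve could be continued. Reversing it, we get $c:(0,\ell]\to S_j$ with $c'=e$, $c(0^+)=0$ and $c(\ell)=p$.

\vspace{0.05in}
{\it Step 4: integration.} By (\ref{e:norm}) and Step 2, $\sigma k>0$ along $c$. Moreover $\frac{d}{ds}\nabla f(c(s))=Hc'=kc'$. Integrating twice and using (\ref{e:norm}),
\[
\sigma f(p)=\int_0^\ell\!\!\int_0^s\sigma k(c(t))\,\langle c'(t),c'(s)\rangle\,dt\,ds .
\]
The inner product is non-negative, because both vectors lie in the same quadrant, and it is positive for $t$ near $s$. Thus $\sigma f(p)>0$.
\end{proof}

\subsection{The sign across an arc}

\begin{proof}[Proof of Proposition \ref{p:arc}]
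If the conclusion fails, then $f\le0$ on $S_j$ by (A). As $f>0$ on $S_{j-1}$, it follows that $f=0$ on $\gamma_j$, and that $\nabla f=wN$ there with $w\le0$.

Differentiate $w=\langle\nabla f,N\rangle$ along $T$. The derivative of $N$ is tangent to $\gamma_j$, and so is orthogonal to $\nabla f$. By (\ref{e:off}),
\[
T(w)=H(T,N)=\tfrac12\delta\sin2\phi_j>0 .
\]
Since $w\to0$ at the origin, we get $w>0$, a contradiction.
\end{proof}

\section{{\bf Existence of Adapted Partitions}}

We reduce conditions (A) to (C) to finitely many sign conditions on the 3-jet of $f$, and cut along the corresponding zero sets.

\subsection{Sign conditions}

\begin{Lem}\label{l:five}
There are functions $G_1,\dots,G_5$, each a polynomial in $x$, $y$ and the derivatives of $f$ of order at most three, with the following property. A partition is adapted if every $G_i$ has constant sign on each sector and $H(T,N)$ has constant sign on each arc.
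\end{Lem}

\begin{proof}
On a connected set, a continuous function $\psi$ is confined if $\sin2\psi$ has constant sign. So (\ref{e:off}) gives (C), and it gives (B) if we take
\[
G_1=f_{xy},\qquad G_2=H(z,Jz).
\]
Take $G_3=f$. It remains to control the signs of $g_i=e_i(k_i)$. Differentiating $k_i=H(e_i,e_i)$ shows that $g_i=D^3f(e_i,e_i,e_i)$. Consider the polynomial in $t$
\[
P(t)=\sum f_{abc}\,f_{a'b'c'}\,M_{aa'}M_{bb'}M_{cc'},\qquad M=H-t\Id,
\]
where all six indices are summed. We have $M=\delta\,e_1\otimes e_1$ at $t=k_2$ and $M=-\delta\,e_2\otimes e_2$ at $t=k_1$. Hence $P(k_2)=\delta^3g_1^2$ and $P(k_1)=-\delta^3g_2^2$. Put
\[
G_4=P(k_1)+P(k_2)=\delta^3(g_1^2-g_2^2),\qquad G_5=P(k_1)P(k_2)=-\delta^6g_1^2g_2^2 .
\]
These are symmetric in $k_1,k_2$, so they are polynomials in the derivatives of $f$. Their signs at a point determine which of $g_1,g_2$ vanish there. On a sector, each $g_i$ is therefore identically zero or nowhere zero, and by continuity it has constant sign.
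\end{proof}

\subsection{Analytic functions}

We use the following classical consequence of the Weierstrass preparation theorem and Puiseux's theorem (see \cite{KP}). If $G\not\equiv0$ is real-analytic near $0\in{\mathbb R}^2$, then in a small punctured disc its zero set is a finite union of disjoint arcs. Each is parameterized for small $t>0$ by a non-constant convergent power series $c(t)$ with $c(0)=0$.

\begin{proof}[Proof of Proposition \ref{p:exist}]
Let $G$ be the product of $y$ and of those $G_i$ that do not vanish identically. The factor $y$ ensures that there are arcs. Each arc has the form $c(t)=t^qv(t)$ with $q\ge1$ and $v(0)\ne0$, so $|c(t)|$ has positive derivative for small $t>0$. For small $R$ the arcs are thus disjoint analytic graphs $\theta=\theta_j(r)$, and their lifts form a partition. Every $G_i$ has constant sign on each of its sectors.

Along an arc, $H(T,N)$ is a positive multiple of $H(c',Jc')$. This is a convergent power series in $t$, so it has constant sign for small $t>0$. Shrink $R$ accordingly and apply Lemma \ref{l:five}.
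\end{proof}

The proof of the Main Theorem is now complete.

\subsection{Definable functions}

Only finiteness was used above, so the result extends to a class of surfaces of finite differentiability. This class includes all semialgebraic $C^3$ surfaces.

\begin{Thm}\label{t:omin}
Let $S$ be a $C^3$ immersed surface which is locally the graph of a function definable in an o-minimal expansion of the real field. Then its isolated umbilic points have index at most $1$. If $S$ is a sphere, it has at least two umbilic points.
\end{Thm}

\begin{proof}
The local constructions of section \ref{s:reform} preserve definability. The support function is $C^3$, since its gradient is the tangential part of the $C^2$ map $X$. So $f$ is $C^3$, and $f$ and the $G_i$ are definable.

The $C^2$ cell decomposition theorem \cite[Chapters 3 and 7]{vdD} gives the following. For finitely many definable functions on $(0,R]\times(-1,1)$, and after shrinking $R$, there are finitely many disjoint graphs of definable $C^2$ functions on $(0,R]$ such that each given function has constant sign on each complementary strip. Apply this to the $G_i$ on the half-discs $y>0$ and $y<0$, in the coordinates $(r,x/r)$. Together with the two halves of the $x$-axis, the resulting arcs form a partition.

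On each arc $H(T,N)$ is a definable function of $r$, so it has constant sign for small $r$. By Lemma \ref{l:five} the partition is adapted for small $R$. Section \ref{s:proof} and the Poincar\'e--Hopf theorem finish the proof.
\end{proof}

\section{{\bf Concluding Remarks}}

\noindent{\bf Background}

After Hamburger \cite{Ham}, shorter proofs of Theorem \ref{t:index} were put forward by Bol \cite{Bol}, Klotz \cite{Kl} and Titus \cite{Ti}. Scherbel \cite{Sch} and Ivanov \cite{Iv} returned to the problem to correct and complete the arguments; see \cite{GH} for this history. Guckenheimer \cite{Gu} has proposed a short bifurcation argument, whose theorems are stated for spheres perturbed by a homogeneous polynomial.

We share with Hamburger's approach the passage to a support function and the use of branches of analytic curves through the umbilic point. That approach compares the expansions of the branches through successive degenerate cases, which accounts for its length. Here no two expansions are compared, because Propositions \ref{p:sector} and \ref{p:arc} hold whatever the order of contact between neighbouring arcs.

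Reading an index from sectors is an idea of Bendixson \cite{Be}. The earlier work closest in spirit is that of Lazarovici \cite{La} and Smyth \cite{Sm} on obstructions to elliptic sectors in principal foliations. Ghomi and Howard \cite{GH} applied the divergence theorem to the Conjecture in a different, global way. To our knowledge, the argument by the sign of $f$ and Theorem \ref{t:omin} are new.

\vspace{0.1in}

\noindent{\bf Holomorphic discs}

Example \ref{ex} shows that the argument of \cite{GK} contains an error, and one false step can be exhibited directly. Sections 2.3 and 6.3 of that paper rest on the following claim. The normal lines of any umbilic-free convex hemisphere, viewed as a surface in $TS^2$, contain the boundary of a holomorphic disc which is a graph over a domain in that hemisphere.

The example of such a hemisphere given in sections 2.1 and 4.1 of \cite{GK} is $\eta=\Phi(\xi)=(1+|\xi|^2)^2\bar\xi$, in holomorphic coordinates $(\xi,\eta)\in{\mathbb C}^2$. It admits no such disc, as a device of Wermer \cite{We} shows.

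\begin{Prop}
Let $D$ be the unit disc, and let $(\xi,\eta):\overline D\to{\mathbb C}^2$ be continuous, holomorphic in $D$, and satisfy $\eta=\Phi(\xi)$ on $\partial D$. Then $(\xi,\eta)$ is constant.
\end{Prop}

\begin{proof}
The map $\overline\Phi$ is the gradient of the strictly convex function $(1+|\xi|^2)^3/6$. Hence $\operatorname{Re}[(\xi-a)(\Phi(\xi)-\Phi(a))]>0$ whenever $\xi\ne a$. Take $a=\xi(0)$. The harmonic function $\operatorname{Re}[(\xi-a)(\eta-\Phi(a))]$ is non-negative on $\partial D$ and zero at the centre, so it vanishes on $\partial D$. Thus $(\xi,\eta)=(a,\Phi(a))$ on $\partial D$, and hence on $D$.
\end{proof}

\noindent{\bf The local bound for smooth surfaces}

For $C^\infty$ surfaces there is no bound on the index: every value $1+q/2$, with $q$ a positive integer, occurs \cite{AU}. The bound $I\le1$ does survive for a $C^\infty$ function with $|f_{zz}|\ge c\,r^q$ near the origin, for some $c>0$. Indeed, replacing $f$ by its Taylor polynomial of degree $q+2$ changes $f_{zz}$ by $O(r^{q+1})$. The umbilic point stays isolated and keeps its index, so Theorem \ref{t:index} applies. This reduction is due to Gutierrez, Mercuri and S\'anchez-Bringas \cite{GMS}.

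\appendix
\section{Notation}

\noindent
\begin{tabular}{ll}
$h$, $f$ & support function, and $f=(1+|z|^2)h$, later normalized by (\ref{e:norm})\\
$H$ & Euclidean Hessian of $f$\\
$k_1>k_2$, $\delta$ & eigenvalues of $H$, and their difference\\
$e_1$, $e_2$, $\alpha$ & unit eigenvectors of $H$, and the angle of $e_1$\\
$I$ & index of the umbilic point\\
$J$ & rotation through $\pi/2$\\
$\gamma_j$, $S_j$ & arcs and sectors of a partition\\
$T$, $N$, $\tau_j$ & unit tangent and normal of $\gamma_j$, and the angle of $T$\\
$\phi_j$ & angle from $T$ to $e_1$ along $\gamma_j$
\end{tabular}

\end{document}
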